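\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\thick}{M_{\rm thick}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp stability of negatively curved Einstein metrics]
{Sharp stability of negatively curved Einstein metrics in dimensions at least $4$}
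\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J\"ackel proved that a closed negatively curved manifold of dimension at least four that is almost Einstein in $C^0$ and in $L^2$ carries a nearby Einstein metric, provided that its thin part is exactly hyperbolic and that $\nabla\Ric$ is bounded. We remove the derivative bound, and instead of hyperbolicity we only ask that the errors decay like the reciprocal of the distance to the thick part. We also show that curvature within $\eps/\log(\vol)$ of $-1$ suffices, without any integral assumption. Both rates are optimal in every dimension $n\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

When can an approximate solution of the Einstein equation be corrected to an exact one? In negative curvature, compactness arguments and the Ricci flow (see \cite{Ye93}) give answers in which the admissible error depends on the volume or the diameter. Building on unpublished work of Tian, Hamenst\"adt and J\"ackel \cite[Theorem 1]{HJ22} removed this dependence for almost hyperbolic metrics, assuming a lower bound for the injectivity radius and a weighted $L^2$-bound for the error. For $n\geq4$, J\"ackel \cite[Theorem 1.1]{Jac25} then dispensed with the injectivity radius. He assumes that $\sec\le -K$, that the error is small in $C^0$ and $L^2$, that $\nabla\Ric$ is bounded, and that the thin part is exactly hyperbolic, and he suggests that the last assumption might be relaxed. We determine the optimal decay that can take its place.

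All manifolds are connected, and \emph{Einstein} means $\Ric(g)=-(n-1)g$. For a closed manifold $(M,\bar g)$ with $\sec\in[-n,0)$ we write
\[
 E=\Ric(\bar g)+(n-1)\bar g,\qquad \thick=\{\inj\ge\mu_n\},\qquad D=1+d(\cdot,\thick),
\]
where $\mu_n$ is a Margulis constant for this curvature range. The function $|\sec+1|$ is the maximum over all planes at a point.

\begin{thm}\label{thm:main}
Given $n\ge4$ and $K>0$ there are $\delta_0,b>0$, and given in addition $\alpha\in(0,1)$ and $A\ge0$ there are $\eps_0,C>0$, such that the following holds. Suppose that a closed Riemannian $n$-manifold $(M,\bar g)$ satisfies, for some $\eps\le\eps_0$ and $\delta\in[0,\delta_0]$,
\begin{enumerate}[(i)]
\item $|E|\le \eps\, e^{-b\delta D}/D$ and $\|E\|_{L^2(M)}\le\eps$;
\item $\sec\le -K$;
\item $|\sec+1|\le \delta+A/D$.
\end{enumerate}
Then $M$ carries an Einstein metric $g_0$ with
\[
 \|g_0-\bar g\|_{C^{1,\alpha}(M)}\le C\eps\qquad\text{and}\qquad \sec(g_0)\le -K+C\sqrt\eps<0 .
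\]
If moreover $|\nabla\Ric(\bar g)|\le\Lambda$, then $\|g_0-\bar g\|_{C^{2,\alpha}(M)}\le C'\eps^{1-\alpha}$, where $C'$ also depends on $\Lambda$.
\end{thm}

If the thin part is hyperbolic, then $E=0$ where $D>1$, and (iii) holds with $\delta=0$ and $A=n$. So Theorem \ref{thm:main} contains \cite[Theorem 1.1]{Jac25}. The case $\delta=0$ allows errors of order $1/D$ in the thin part. The case $\delta>0$ allows a fixed amount of pinching there, independent of $\eps$, if $E$ decays at a small exponential rate. For comparison, the three-dimensional result \cite[Theorem 2]{HJ22} requires the curvature error and two of its derivatives to decay faster than $e^{-2D}$.

For almost hyperbolic metrics, $L^2$ can be replaced by any $L^p$, with constants that do not depend on $p$.

\begin{thm}\label{thm:Lp}
Given $n\ge4$ and $\alpha\in(0,1)$ there are $\eps_0,C>0$ such that the following holds. Suppose that a closed Riemannian $n$-manifold $(M,\bar g)$ satisfies, for some $\eps\le\eps_0$ and $p\in[2,\infty)$,
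\[
 |\sec+1|\le\frac{\eps}{p+D}\qquad\text{and}\qquad \|E\|_{L^p(M)}\le\frac{\eps}{p}.
\]
Then $M$ carries an Einstein metric $g_0$ with $\|g_0-\bar g\|_{C^{1,\alpha}(M)}\le C\eps$ and $|\sec(g_0)+1|\le C\sqrt\eps$.
\end{thm}

Taking $p$ of order $\log\vol(M)$ gives a purely pointwise criterion.

\begin{cor}\label{cor:vol}
After adjusting $\eps_0$ and $C$, the conclusion of Theorem \ref{thm:Lp} holds for every closed Riemannian $n$-manifold, $n\ge4$, with
\[
 |\sec+1|\le\frac{\eps}{\log(2+\vol(M))},\qquad \eps\le\eps_0 .
\]
\end{cor}

One would like to drop every assumption on the thin part, or to let the pinching constant depend on $n$ alone. Both are impossible, and the rates above are the correct ones.

\begin{thm}\label{thm:sharp}
For $n\ge4$ there are $C,\tau_0>0$ such that for each $\tau\in(0,\tau_0]$ there are closed Riemannian $n$-manifolds $(M_i,\bar g_i)$ of volumes $v_i\to\infty$ with the following properties:
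\begin{enumerate}[(a)]
\item $|\sec+1|+|\nabla\Ric|\le C\tau/\log v_i$, and $\|E\|_{L^2(M_i)}\to0$;
\item $D\le C\log v_i$, and $\bar g_i$ is hyperbolic where $D\le C^{-1}\log v_i$;
\item no Einstein metric $g$ on $M_i$ satisfies $\|g-\bar g_i\|_{C^1(M_i)}\le\tau$.
\end{enumerate}
If $n\ge8$ is divisible by $4$, there are also $\delta_n>0$ and a sequence satisfying (a) and (b) with $\tau=1$ such that no $M_i$ carries any Einstein metric with $|\sec+1|\le\delta_n$.
\end{thm}

Hence, if $\psi$ is any positive function tending to infinity, the bound $\eps/D$ in the case $\delta=0$ of Theorem \ref{thm:main} cannot be replaced by $\eps\psi(D)/D$, and the bound in Corollary \ref{cor:vol} cannot be multiplied by $\psi(\vol(M))$. Letting $\tau\to0$ shows that the distance $C\eps$ is optimal as well. In particular, hyperbolicity of the thin part in \cite{Jac25} cannot be weakened to mere $\eps$-pinching in any dimension; for $n=3$ this was known from \cite[Proposition 6.1]{HJ22}. Theorem \ref{thm:sharp} also rules out the statement announced in the preprint \cite{And03}, that a pinching constant depending only on $n$ yields a nearby Einstein metric.

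Two questions remain open. We do not know whether (iii) can be omitted from Theorem \ref{thm:main} when $E$ decays fast enough. Nor do we decide whether every sufficiently pinched manifold carries \emph{some} Einstein metric, possibly far from constant curvature; see \cite[Section 4]{FO04} for this problem.

\subsection{Strategy}

We use the continuity method for the inverse of the metric, so the work lies in an a priori estimate for a nonlinear equation. As in \cite{HJ22,Jac25}, Koiso's inequality \cite{Koi78} controls the solution $h$ in $L^2$, and the problem is to pass from $L^2$ to $C^0$ deep inside a Margulis tube.

The main tool is a Bochner inequality on the universal cover with the weight $\cosh^{-(n-1)}r$, where $r$ is the distance to a point $x$ (Proposition \ref{prop:bochner}). Testing Koiso's formula against a weight that decays at about the rate of volume growth is an idea from \cite{And03}. At exactly this rate there is no spectral gap, because of the bounded Einstein deformations of hyperbolic cusps that also govern the analysis in \cite{Bam12,HJ22}. We show that the quadratic form is nevertheless a sum of squares, and that the nonlinear terms are dominated by the same squares. This bounds $h$ near $x$ by $\rho\sup_{B(x,\rho)}|E|$ plus a term involving the mean of $|h|$ over $B(x,\rho)$. The radius $\rho$ will be comparable to $D(x)$, which explains the rate $1/D$.

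The mean is controlled by counting preimages. J\"ackel's count \cite[Section 3]{Jac25} uses hyperbolic geometry. We prove a version with a weaker exponent that is valid in variable curvature and is sufficient here.

\subsection{Structure of the article}

Section \ref{sec:prelim} sets up the equation and its basic estimates. The counting result is proved in Section \ref{sec:count} and the Bochner inequality in Section \ref{sec:bochner}. They are combined in Section \ref{sec:apriori}. Section \ref{sec:proofs} contains the proofs of the existence results, and Section \ref{sec:examples} the counterexamples.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:proofs}, $(M,\bar g)$ is closed, $n\ge4$, $\sec\le-K$, and $|E|\le\eps$ with $\eps$ small in terms of $n$ and $K$. In particular $\sec\ge-n$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $K$. We use the same letter for a tensor on $M$ and for its lift under the universal covering $\pi\colon\tilde M\to M$.

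\subsection{The Einstein operator}

Norms, covariant derivatives and integrals refer to $\bar g$. We work in $\bar g$-orthonormal frames, sum over repeated indices, and regard symmetric $2$-tensors as endomorphisms. Put $(\Rc h)_{ij}=\langle R(e_i,e_k)e_l,e_j\rangle h_{kl}$, so that $\Rc I=\Ric(\bar g)$.

Given another metric $g$, write
\[
 G=g^{-1}=I+h,\qquad \nabla^g=\nabla+B,\qquad X^i=-G_{kl}B^i_{kl}.
\]
Thus $X$ is the tension field of the identity map $(M,g)\to(M,\bar g)$. We use the Einstein operator in DeTurck's gauge with raised indices,
\[
 \Phi(h)=G\,\big(2\Ric(g)+2(n-1)g+\mathcal L_Xg\big)\,G .
\]
Note that $\Phi(0)=2E$.

\begin{lem}\label{lem:operator}
With $\cB_{ij}=G_{kk'}G_{ll'}B^i_{kl}B^j_{k'l'}$ we have
\[
 \Phi(h)=G_{kl}\nabla_k\nabla_lh-2\cB+(\Rc h)G+G(\Rc h)+EG+GE .
\]
If $\Phi(h)=0$, then $g$ is Einstein.
\end{lem}

\begin{proof}
Let $\phi$ be the differential of the identity map, a section of $T^*M\otimes TM$. Use $\nabla^g$ on the first factor and $\nabla$ on the second. Then the covariant derivative of $\phi$ is $-B$, and by the Weitzenb\"ock formula of Eells and Sampson \cite{ES64} its Laplacian is $\nabla X+G\,\Ric(g)-\Rc G$. Taking the Laplacian of $G_{ij}=g^{kl}\phi^i_k\phi^j_l$ gives
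\[
 G_{kl}\nabla_k\nabla_lG+\nabla_XG=2\cB+(\nabla X)G+G(\nabla X)^T+2G\,\Ric(g)\,G-(\Rc G)G-G(\Rc G).
\]
The formula follows, since $G(\mathcal L_Xg)G=(\nabla X)G+G(\nabla X)^T-\nabla_XG$ and $\Rc G=E-(n-1)I+\Rc h$.

If $\Phi(h)=0$, then $g$ is a closed expanding Ricci soliton, and these are known to be Einstein. Indeed, put $E_g=\Ric(g)+(n-1)g$ and $u=\tr_gE_g$. The variation of the scalar curvature in the direction $\mathcal L_Xg=-2E_g$ gives $\Delta_gu-X(u)=2(n-1)u-2|E_g|_g^2$. So $u\ge0$ by the minimum principle. As $u=-\dv_gX$, we get $u=0$ and then $E_g=0$.
\end{proof}

Let $\eta=\eta(n,K)>0$ be a small constant, to be decreased finitely many times.

\begin{definition}
A \emph{small solution} is a symmetric tensor $h$ of class $C^{2,\alpha}$ with $\|h\|_{C^1}\le\eta$ and $\Phi(h)=2\zeta E$ for some $\zeta\in[0,1]$.
\end{definition}

A small solution is smooth and satisfies
\begin{equation}\label{eq:pde}
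 G_{kl}\nabla_k\nabla_lh=2\cB-(\Rc h)G-G(\Rc h)+f,\qquad |f|\le C|E|,\quad |\cB|\le C|\nabla h|^2 .
\end{equation}

\subsection{Local estimates}

Since $\tilde M$ has bounded curvature and infinite injectivity radius, it is covered by harmonic charts of uniform size in which $\bar g$ is bounded in $W^{2,j}$ for every $j<\infty$. If $|\nabla\Ric|\le\Lambda$, it is also bounded in $C^{2,\alpha}$ \cite{JK82,And90}. As in \cite{Jac25}, H\"older norms on $M$ are those of the lift in such charts. For a small solution, the right side of \eqref{eq:pde} is $O(|h|+|\nabla h|+|E|)$. So the interior $L^j$-estimates give, for $\tilde x\in\tilde M$ and $n\le j<\infty$,
\begin{equation}\label{eq:local}
 \|h\|_{W^{2,j}(B(\tilde x,1/2))}\le C_j\big(\|h\|_{L^2(B(\tilde x,1))}+\|E\|_{L^j(B(\tilde x,1))}\big).
\end{equation}
The left side controls $|h|(\tilde x)$ for $j=n$, and the local $C^{1,\alpha}$-norm for $j>n/(1-\alpha)$.

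\subsection{$L^2$-estimates}

For every symmetric tensor $h$ of class $C^1$, Koiso's inequality \cite{Koi78} reads
\begin{equation}\label{eq:koiso}
 c\int_M\big(|h|^2+|\nabla h|^2\big)\le\int_M\big(|\nabla h|^2-2\langle\Rc h,h\rangle\big).
\end{equation}
We recall the reason. One has
\[
 \int_M|\nabla h|^2\ge\int_M\nabla_ih_{jk}\nabla_jh_{ik}=\int_M\big(|\dv h|^2-\langle\Ric\, h,h\rangle+\langle\Rc h,h\rangle\big),
\]
and in an eigenbasis of $h$ with eigenvalues $h_i$,
\[
 -\langle\Ric\, h,h\rangle-\langle\Rc h,h\rangle=-\sum_{i<j}\sec(e_i,e_j)(h_i+h_j)^2\ge(n-2)K|h|^2 .
\]
The gradient term on the left of \eqref{eq:koiso} can then be added because $\Rc$ is bounded.

\begin{lem}\label{lem:L2}
Let $\Phi(h)=2\zeta E$ with $\zeta\in[0,1]$ and $\|h\|_{C^0}\le\eta$. Then for every positive $W\in C^1(M)$,
\[
 \int_MW|h|^2\le C\int_MW|E|^2+C\int_M\frac{|\nabla W|^2}{W}|h|^2 .
\]
\end{lem}

\begin{proof}
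Write \eqref{eq:pde} as $\Delta h+2\Rc h=-\nabla_k(h_{kl}\nabla_lh)+O(|h|^2+|\nabla h|^2+|E|)$, where $\Delta=\nabla_k\nabla_k$. Pairing with $-Wh$ and integrating by parts gives
\[
 \int_MW\big(|\nabla h|^2-2\langle\Rc h,h\rangle\big)\le C\int_M\Big(\eta W(|h|^2+|\nabla h|^2)+|\nabla W||h||\nabla h|+W|E||h|\Big).
\]
Now apply \eqref{eq:koiso} to $\sqrt W h$ and absorb terms by Young's inequality.
\end{proof}

\begin{lem}\label{lem:open}
At a small solution $h$, the linearization $D\Phi_h\colon C^{2,\alpha}\to C^{0,\alpha}$ is invertible.
\end{lem}

\begin{proof}
We have
\[
 D\Phi_h(u)=G_{kl}\nabla_k\nabla_lu+u_{kl}\nabla_k\nabla_lh+2\Rc u+O\big((\eta+\eps)(|u|+|\nabla u|)\big).
\]
Pair with $-u$ and integrate the first two terms by parts. The result differs from the right side of \eqref{eq:koiso} for $u$ by at most $C(\eta+\eps)\int(|u|^2+|\nabla u|^2)$. So $D\Phi_h$ is injective. It is elliptic with scalar principal symbol, and thus has index zero.
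\end{proof}

\section{Counting preimages}\label{sec:count}

The goal of this section is the following estimate. For $\rho$ close to $d$, it says that averages over $B(\tilde x,\rho)$ are exponentially small compared with $L^2$-norms on $M$.

\begin{prop}\label{prop:count}
There is $\sigma=\sigma(n,K)\in(0,\frac12)$ such that the following holds if $\eps\le\sigma$. Let $\tilde x$ be a lift of $x\in M$, let $d=d(x,\thick)$ and $0<\rho\le d$. Then every continuous $f\ge0$ on $M$ satisfies
\[
 \int_{B(\tilde x,\rho)}f\le C\,e^{(n-1)\rho/2}\,e^{(n-1-\sigma)d/2}\,\|f\|_{L^2(M)} .
\]
\end{prop}

The gain $\sigma$ comes from the fact that for $n\ge4$ the distance tubes around a closed geodesic cannot have boundaries of small diameter. This fact also underlies known lower bounds for the volume of Margulis tubes; compare \cite{BCD93,Rez95} and \cite[Section 3]{ABBG}.

Let $\gamma$ be a nontrivial deck transformation, $\ell$ its translation length, and $N=\tilde M/\langle\gamma\rangle$. For $z\in\tilde M$ let $V(z)$ be the volume of the unit ball in $N$ around the image of $z$, and let $R(z)$ be the distance from $z$ to the axis of $\gamma$. For $0\le t\le R(z)$, let $z_t$ be the point reached by moving $z$ a distance $t$ straight towards the axis.

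\begin{lem}\label{lem:volume}
There is $\sigma=\sigma(n,K)\in(0,\frac12)$ such that $V(z)\le Ce^{(n-1-3\sigma)t}V(z_t)$ if $\eps\le\sigma$.
\end{lem}

\begin{proof}
Identify each level set of $R$ in $N$ with the unit normal bundle $S$ of the core geodesic. This gives metrics $g_R$ on the connected manifold $S$, with balls $B_R$ and volume measures $\nu_R$. The metrics increase with $R$. For $R\ge1$, Hessian comparison and the Riccati inequality for the mean curvature give
\begin{equation}\label{eq:riccati}
 2c_1\,g_R\le\partial_Rg_R\le C g_R,\qquad \nu_{R+t}\le Ce^{(n-1+\eps)t}\nu_R
\end{equation}
with $c_1=c_1(K)>0$.

\smallskip
\textit{Step 1 (Diameter):} The holonomy of the core is an element of $\mathrm O(n-1)$, so it has an invariant subspace of dimension $1$ or $2$. This subspace is proper because $n\ge4$. The angle with it defines a function from $S$ onto $[0,\pi/2]$. At a small radius depending only on $n$, the normal exponential map changes lengths by at most a factor $2$ compared with the flat model. As $g_R$ increases, the angle is therefore $C$-Lipschitz for all $g_R$ with $R\ge1$. Hence $\mathrm{diam}(S,g_R)\ge c$.

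\smallskip
\textit{Step 2 (Small balls):} Let $R\ge2$, $u\in S$ and $0<\varrho\le1$. By \eqref{eq:riccati}, the set $B_R(u,\varrho)\times(R-\varrho,R+\varrho)\subseteq N$ lies between the balls of radii $c\varrho$ and $2\varrho$ around $(u,R)$, and its volume is comparable to $\varrho\,\nu_R(B_R(u,\varrho))$. By the Bishop--Gromov inequality in $N$, the measure $\nu_R$ is thus uniformly doubling at scales at most $1$, and $\nu_R(B_R(u,1))$ is comparable to $V(u,R)$.

For $\varrho\le c$, Step 1 provides a point $u'$ at distance $2\varrho$ from $u$. The ball $B_R(u',\varrho)$ lies in $B_R(u,3\varrho)\setminus B_R(u,\varrho)$, and by doubling its measure is at least $c\,\nu_R(B_R(u,\varrho))$. So $\nu_R(B_R(u,3\varrho))\ge(1+c)\nu_R(B_R(u,\varrho))$. Iterating, we find $c_2>0$ with
\[
 \nu_R(B_R(u,\varrho))\le C\varrho^{c_2}\,V(u,R)\qquad(0<\varrho\le1).
\]

\smallskip
\textit{Step 3 (Conclusion):} By Bishop--Gromov, $V$ changes by a bounded factor over bounded distances. We may therefore assume that $z_t=(u,R)$ with $R\ge2$. By \eqref{eq:riccati} we have $B_{R+t}(u,1)\subseteq B_R(u,e^{-c_1t})$, and so
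\[
 V(z)\le C\nu_{R+t}(B_{R+t}(u,1))\le Ce^{(n-1+\eps-c_1c_2)t}\,V(z_t).
\]
Any $\sigma<\frac12$ with $4\sigma\le c_1c_2$ will do.
\end{proof}

Fix $\Delta_0=\Delta_0(K)$ such that each side of a geodesic triangle or quadrilateral in $\tilde M$ lies within distance $\Delta_0$ of the other sides.

\begin{lem}\label{lem:orbit}
If $\pi(y)\in\thick$, then $\#\{k\in\bbZ\mid d(y,\gamma^ky)\le2t\}\le Ce^{(n-1-2\sigma)t}$ for all $t\ge0$.
\end{lem}

\begin{proof}
Note that $V(y)\ge c$. Let $o$ be the foot of $y$ on the axis. If $R(y)\le t+\Delta_0$, then Lemma \ref{lem:volume} and $V(o)\le C\ell$ give $1/\ell\le Ce^{(n-1-3\sigma)t}$. The claim follows because the number in question is at most $1+4t/\ell$.

Now let $R(y)>t+\Delta_0$ and $2u=d(y,\gamma^ky)\le2t$. Consider the quadrilateral with vertices $y,o,\gamma^ko,\gamma^ky$. The points $y_u$ and $\gamma^ky_u$ are at distance more than $\Delta_0$ from the axis. If one of them is $\Delta_0$-close to the opposite radial side, then comparing distances to the axis shows $d(y_u,\gamma^ky_u)\le2\Delta_0$. Otherwise both are $\Delta_0$-close to $[y,\gamma^ky]$, hence $2\Delta_0$-close to its midpoint. In either case $d(y_u,\gamma^ky_u)\le4\Delta_0$. The displacement function of $\gamma^k$ is convex and minimal on the axis, so $d(y_t,\gamma^ky_t)\le4\Delta_0$ as well.

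The part of $B(y_t,1)$ in the Dirichlet domain of $\langle\gamma\rangle$ centred at $y_t$ has volume $V(y_t)$. Its translates by these $\gamma^k$ are disjoint and lie in $B(y_t,4\Delta_0+1)$. So their number is at most $C/V(y_t)$, and Lemma \ref{lem:volume} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The open ball $B=B(\tilde x,\rho)$ lies in one component of the preimage of the thin part. By the Margulis lemma \cite[Section 10]{BGS85}, this component has an infinite cyclic stabilizer $\langle\gamma\rangle$ and is disjoint from its other translates. Let $\mathsf m(y)=\#(B\cap\pi^{-1}(y))$. Then
\[
 \int_Bf=\int_M\mathsf mf\le\|\mathsf m\|_{L^2(M)}\|f\|_{L^2(M)},\qquad \|\mathsf m\|^2_{L^2(M)}=\sum_{k\in\bbZ}\vol(B\cap\gamma^kB).
\]
Put $d_k=d(\tilde x,\gamma^k\tilde x)$. The set $B\cap\gamma^kB$ is empty unless $d_k\le2\rho$. By thinness of triangles, it lies in the ball of radius $\rho-d_k/2+2\Delta_0$ around the midpoint of $[\tilde x,\gamma^k\tilde x]$. By Bishop's inequality, its volume is at most $Ce^{\eps d}e^{(n-1)(\rho-d_k/2)}$.

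Lemma \ref{lem:orbit}, applied to a lift of a thick point at distance $d$ from $\tilde x$, gives $\#\{k\mid d_k\le2j\}\le Ce^{(n-1-2\sigma)(d+j)}$. Therefore
\[
 \|\mathsf m\|_{L^2(M)}^2\le Ce^{\eps d}e^{(n-1)\rho}e^{(n-1-2\sigma)d}\sum_{j\ge1}e^{-2\sigma j}\le Ce^{(n-1)\rho}e^{(n-1-\sigma)d}.\qedhere
\]
\end{proof}

\section{A Bochner inequality with critical weight}\label{sec:bochner}

In this section constants depend only on $n$. We work on a ball $B(\tilde x,\rho)\subseteq\tilde M$, possibly with $\rho=\infty$, on which $|\sec+1|\le\omega\le\frac12$. For a parameter $|\kappa|\le\frac12$ and $r=d(\tilde x,\cdot)$, set
\begin{gather*}
 m=n-1-\kappa,\qquad w=\cosh^{-m}r,\qquad \xi=\nabla\log\cosh r,\\
 s=1-|\xi|^2=\cosh^{-2}r,\qquad q=\kappa+(n-\kappa)s .
\end{gather*}
Note that $m\ge\frac52$, $q\ge\kappa$ and $\nabla w=-mw\xi$. By Hessian comparison,
\begin{equation}\label{eq:hess}
 \nabla\xi=I-\xi\otimes\xi+O(\omega),\qquad |w^{-1}\dv(w\xi)-q|\le n\omega ,
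\end{equation}
and the sphere of radius $r<\rho$ has area at most $Ce^{(n-1)(1+\omega)r}$.

\begin{prop}\label{prop:bochner}
For every small solution $h$ there is a vector field $Y$ on $B(\tilde x,\rho)$ with $|Y|\le C|h|(|h|+|\nabla h|)$ and
\[
 w^{-1}\dv(wY)\ge\Big(\frac s2+\frac m2\kappa-\frac{|\kappa|}4-C\omega\Big)|h|^2-C|E||h| .
\]
\end{prop}

We write $F\equiv F'$ if $F-F'=w^{-1}\dv(wY)+O(\omega|h|^2)$ for a vector field $Y$ with $|Y|\le C|h|(|h|+|\nabla h|)$. Thus $\dv Y\equiv m\langle\xi,Y\rangle$ for every such $Y$. We also abbreviate
\[
 t=\tr h,\qquad v=h\xi,\qquad \beta=\dv h-mv,\qquad Z_{kij}=\nabla_kh_{ij}+\xi_ih_{kj}+\xi_jh_{ki}.
\]
The quantities $t$, $v$ and $Z$ vanish for the trivial Einstein variations of a hyperbolic cusp, if $\xi$ is taken to be the gradient of its Busemann function. We have $\Rc h=h-tI+O(\omega|h|)$, and from $Z_{kkj}=(\dv h)_j+v_j+t\xi_j$ we get
\begin{equation}\label{eq:beta}
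 |\beta|\le C(|Z|+|v|+|t|).
\end{equation}

\subsection{The quadratic terms}

Pairing the linearized equation with $wh$ leads to
\[
 \cQ=|\nabla h|^2-2|h|^2+2t^2+\tfrac m2q|h|^2 .
\]

\begin{lem}\label{lem:squares}
For every smooth symmetric $h$ there is a function $J$ with $\cQ\equiv J$ and
\[
 J\ge c\big(|Z|^2+|v|^2+t^2\big)+\big(s+\tfrac m2\kappa\big)|h|^2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:hess},
\begin{equation}\label{eq:product}
 \xi_jh_{ik}\nabla_ih_{jk}=\langle h,\nabla v\rangle-|h|^2+|v|^2+O(\omega|h|^2).
\end{equation}
The choices $Y=|h|^2\xi$ and $Y=hv$ therefore give
\begin{equation}\label{eq:parts1}
 \langle\xi,\nabla|h|^2\rangle\equiv-q|h|^2,\qquad \xi_jh_{ik}\nabla_ih_{jk}\equiv-\langle\beta,v\rangle-|h|^2+|v|^2 .
\end{equation}
Next take $Y_i=h_{jk}\nabla_jh_{ik}-h_{ik}\beta_k$. The Ricci identity and \eqref{eq:product} show that, up to $O(\omega|h|^2)$,
\begin{align*}
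 \dv Y&=\nabla_ih_{jk}\nabla_jh_{ik}-n|h|^2+t^2+m\langle h,\nabla v\rangle-\langle\dv h,\beta\rangle,\\
 m\langle\xi,Y\rangle&=m\langle h,\nabla v\rangle-m|h|^2+m|v|^2-m\langle v,\beta\rangle .
\end{align*}
Hence
\begin{equation}\label{eq:parts2}
 \nabla_ih_{jk}\nabla_jh_{ik}\equiv|\beta|^2+(n-m)|h|^2+m|v|^2-t^2 .
\end{equation}

Put $T_{ijk}=\nabla_ih_{jk}-\nabla_jh_{ik}-\xi_ih_{jk}+\xi_jh_{ik}$. Expanding the squares,
\begin{align}
 \tfrac12|T|^2&=|\nabla h|^2-\nabla_ih_{jk}\nabla_jh_{ik}-\langle\xi,\nabla|h|^2\rangle+2\xi_jh_{ik}\nabla_ih_{jk}+|\xi|^2|h|^2-|v|^2,\notag\\
 |Z|^2&=|\nabla h|^2+4\xi_jh_{ik}\nabla_ih_{jk}+2|\xi|^2|h|^2+2|v|^2.\label{eq:Z}
\end{align}
Inserting \eqref{eq:parts1} and \eqref{eq:parts2}, we obtain two expressions for $\cQ$:
\begin{align*}
 \cQ&\equiv\tfrac12|T|^2+|\beta+v|^2+(m-2)|v|^2+t^2+\big(s+\kappa+(\tfrac m2-1)q\big)|h|^2,\\
 \cQ&\equiv|Z|^2+4\langle\beta,v\rangle-6|v|^2+2t^2+\big(2s+\tfrac m2q\big)|h|^2 .
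\end{align*}
Since $m\ge\frac52$ and $q\ge\kappa$, the first is at least $\frac12|v|^2+t^2+(s+\frac m2\kappa)|h|^2$. By \eqref{eq:beta}, the second is at least $\frac12|Z|^2-C|v|^2+(s+\frac m2\kappa)|h|^2$. Let $J$ be a convex combination with a small weight on the second.
\end{proof}

\subsection{The nonlinear terms}

A cubic error $O(|h|^3)$ cannot be absorbed by $J$, because $s$ decays. We avoid such errors by replacing $\frac12|h|^2$ with
\[
 U=\tr G-\log\det G-n=\tfrac12|h|^2+O(|h|^3).
\]
Put $H=I-g$, so that $H=gh$ and $GH=HG=h$. For a tensor $P^i_{kl}$ that is symmetric in $k$ and $l$, define
\[
 \mathcal N(P)=G_{kk'}G_{ll'}P^i_{kl}P^i_{k'l'}+G_{kl}P^i_{kj}P^j_{li}.
\]
The identity $\nabla^gG=0$ means
\begin{equation}\label{eq:compat}
 \nabla_kh_{ij}=-B^i_{kl}G_{lj}-B^j_{kl}G_{li}.
\end{equation}

\begin{lem}\label{lem:null}
If $|h|\le\eta$, then $2\mathcal N(B)=|\nabla h|^2+O\big(|h|(|Z|^2+|v|^2)\big)$.
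\end{lem}

\begin{proof}
Let $P^i_{kl}=B^i_{kl}-\xi_iH_{kl}$. By \eqref{eq:compat},
\[
 Z_{kij}=-P^i_{kl}G_{lj}-P^j_{kl}G_{li}.
\]
For $G=I$ this linear map $P\mapsto Z$ is invertible, as in the formula for the Christoffel symbols, and $|Z|^2=2\mathcal N(P)$. So in general $|P|\le C|Z|$ and $2\mathcal N(P)=|Z|^2+O(|h||Z|^2)$. Direct substitution gives
\begin{align*}
 \mathcal N(B)&=\mathcal N(P)+2\xi_iP^i_{kl}(Gh)_{kl}+2P^i_{kl}\xi_lh_{ki}+|\xi|^2|h|^2+\langle gv,v\rangle,\\
 -\xi_jh_{ki}Z_{kij}&=\xi_iP^i_{kl}(Gh)_{kl}+P^i_{kl}\xi_lh_{ki}+P^i_{kl}v_lh_{ki}.
\end{align*}
Consequently
\[
 2\mathcal N(B)=|Z|^2-4\xi_jh_{ki}Z_{kij}+2|\xi|^2|h|^2+2|v|^2+O\big(|h|(|Z|^2+|v|^2)\big).
\]
The first four terms add up to $|\nabla h|^2$, because $\nabla_kh_{ij}=Z_{kij}-\xi_ih_{kj}-\xi_jh_{ki}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bochner}]
We have $\nabla_lU=\langle H,\nabla_lh\rangle=\langle H,Z_l\rangle-2\langle gv,he_l\rangle$, so
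\begin{equation}\label{eq:gradU}
 |\nabla U|\le C|h|(|Z|+|v|).
\end{equation}
Differentiating once more,
\[
 G_{kl}\nabla_k\nabla_lU=\langle H,G_{kl}\nabla_k\nabla_lh\rangle+G_{kl}\tr(g\,\nabla_kh\,g\,\nabla_lh).
\]
By \eqref{eq:compat}, the last term equals $2\tr(g\cB)+2G_{kl}B^i_{kj}B^j_{li}$. With \eqref{eq:pde} we arrive at
\[
 G_{kl}\nabla_k\nabla_lU=2\mathcal N(B)-2\langle\Rc h,h\rangle+\langle H,f\rangle .
\]
On the other hand, the choice $Y=G\nabla U+mU\xi$ and \eqref{eq:hess} give
\[
 G_{kl}\nabla_k\nabla_lU\equiv-mqU-\langle\beta,\nabla U\rangle .
\]
Compare the two expressions, using Lemma \ref{lem:null}, \eqref{eq:beta}, \eqref{eq:gradU} and $|q|\le C(s+|\kappa|)$. It follows that $\cQ\equiv\mathcal R$ for a function $\mathcal R$ with
\[
 |\mathcal R|\le C\eta\big(|Z|^2+|v|^2+t^2+(s+|\kappa|)|h|^2\big)+C|E||h| .
\]
So $J-\mathcal R\equiv0$, and for small $\eta$ the claim follows from Lemma \ref{lem:squares}.
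\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{From $L^p$ to $C^{1,\alpha}$}

Here we use the weight with $\kappa\ge0$.

\begin{prop}\label{prop:sup}
There are $\delta_0,b>0$, depending only on $n$ and $K$, such that the following holds. Assume (ii), (iii) and the pointwise bound in (i) of Theorem \ref{thm:main}. Let $p=2$, or let $\delta=0$ and $p\in[2,\infty)$. Then every small solution satisfies
\[
 \|h\|_{C^{1,\alpha}(M)}\le C\big(\eps+\|h\|_{L^p(M)}\big),
\]
where $C=C(n,K,A,\alpha)$ does not depend on $p$.
\end{prop}

\begin{proof}
We will show for all $\tilde x\in\tilde M$ that
\begin{equation}\label{eq:claim}
 \|h\|^2_{L^2(B(\tilde x,1))}\le C\big(\eps+\|h\|_{L^p(M)}\big)\|h\|_{C^1(M)}+C\|h\|_{L^p(M)}^2 .
\end{equation}
The proposition follows from this by \eqref{eq:local} and Young's inequality.

Choose $C_0=C_0(n)\ge1$ so large that, for $\kappa=C_0\omega\le\frac12$, the coefficient of $|h|^2$ in Proposition \ref{prop:bochner} is at least $s/2$. Set
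\[
 C_1=C_0+n-1,\qquad\theta=\frac\sigma{2n},\qquad\delta_0=\frac{\sigma}{4C_1},\qquad b=\frac{C_1}\theta,\qquad d_0=4+\frac{4C_0A}{\theta}.
\]
Let $d=d(\pi(\tilde x),\thick)$.

\smallskip
\textit{Step 1 ($d\le d_0$):} A deck transformation that moves $\tilde x$ by at most $2$ moves a fixed lift of a thick point by at most $2+2d_0$. The number of these is bounded by volume comparison. So $\pi$ has bounded multiplicity on $B(\tilde x,1)$, and H\"older's inequality gives $\|h\|_{L^2(B(\tilde x,1))}\le C\|h\|_{L^p(M)}$.

\smallskip
\textit{Step 2 ($d>d_0$):} Let $\rho=(1-\theta)d$ and $B=B(\tilde x,\rho)$. On $B$ we have $D\ge\theta d$, and hence
\[
 |\sec+1|\le\omega:=\delta+\frac A{\theta d},\qquad |E|\le\frac{\eps\,e^{-C_1\delta d}}{\theta d}.
\]
Note that $\kappa:=C_0\omega\le\frac12$ and $e^{C_1\omega\rho}\le Ce^{C_1\delta d}$. Integrate the inequality of Proposition \ref{prop:bochner} over $B(\tilde x,\rho')$ and average over $\rho'\in[\rho-1,\rho]$. By the divergence theorem,
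\begin{equation}\label{eq:stokes}
 \|h\|^2_{L^2(B(\tilde x,1))}\le C\int_Bw|E||h|+C\|h\|_{C^1}\,e^{-m\rho}\int_B|h| .
\end{equation}
The area bound for spheres gives $\int_Bw\le C\rho\,e^{C_1\omega\rho}\le Cd\,e^{C_1\delta d}$. So the first term on the right is at most $C\eps\|h\|_{C^0}$.

For the second term we apply Proposition \ref{prop:count} to $|h|^{p/2}$. By the choice of $\theta$, the exponential factor there is at most $e^{(n-1)\rho-\sigma d/4}$. Thus
\[
 \int_B|h|\le\vol(B)^{1-2/p}\Big(\int_B|h|^{p/2}\Big)^{2/p}\le Ce^{(n-1)(1+\omega)\rho}\,e^{-\sigma d/(2p)}\|h\|_{L^p(M)} .
\]
The second term in \eqref{eq:stokes} is therefore at most $Ce^{C_1\delta d-\sigma d/(2p)}\|h\|_{C^1}\|h\|_{L^p(M)}$. In both cases of the proposition the exponent is nonpositive. This proves \eqref{eq:claim}.
\end{proof}

\subsection{The $L^p$-estimate}

Here we use the weight with $\kappa<0$.

\begin{prop}\label{prop:Lp}
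There are $c_0,C>0$, depending only on $n$, such that if $n+2\le p<\infty$ and $|\sec+1|\le c_0/p$ on $M$, then every small solution satisfies
\[
 \|h\|_{L^p(M)}\le Cp\,\|E\|_{L^p(M)} .
\]
\end{prop}

\begin{proof}
We may take $K=\frac12$ and assume $h\ne0$. Let $\vartheta=\vartheta(n)\in(0,1)$ be small, to be fixed at the end. Put $\lambda=\vartheta/p$, $\kappa=-\lambda$ and $c_0=\vartheta/(2n)$, so that we can take $\omega=\lambda/(2n)$ on all of $\tilde M$. For a function $F$ on $M$ define
\[
 \cK F(x)=\int_{\tilde M}wF,\qquad\cK_0F(x)=\int_{\tilde M}swF,
\]
where $w$ and $s$ are centred at a lift of $x$. The kernels are symmetric, and $\int w\le C/\lambda$, $\int sw\le C$. So $\cK$ and $\cK_0$ are symmetric operators of norm at most $C/\lambda$ and $C$, respectively, on every $L^j(M)$ with $1\le j\le\infty$.

\smallskip
\textit{Step 1 (Pointwise bound):} Integrate Proposition \ref{prop:bochner} over $\tilde M$. The boundary terms vanish at infinity, so
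\[
 \cK_0|h|^2\le C\cK(|E||h|)+C\lambda\cK|h|^2\le C\lambda^{-1}\cK|E|^2+C\lambda\cK|h|^2 .
\]
Together with \eqref{eq:local} for $j=n$, this gives
\begin{equation}\label{eq:pointwise}
 |h|^2\le C(\cK_0|E|^n)^{2/n}+C\lambda^{-1}\cK|E|^2+C\lambda\cK|h|^2 .
\end{equation}

\smallskip
\textit{Step 2 (Duality):} Let $a=p/2\ge3$, and let $a'$ be the conjugate exponent. Choose a continuous $F\ge0$ with $\|F\|_{a'}=1$ and $\int F|h|^2=\|h\|_p^2$, and put $W=\cK F$. This is a positive $C^2$-function with $\|W\|_{a'}\le C/\lambda$. Integrate \eqref{eq:pointwise} against $F$, using $p\ge n$ for the first term, and then apply Lemma \ref{lem:L2}:
\begin{equation}\label{eq:dual}
\begin{split}
 \|h\|_p^2&\le C\lambda^{-2}\|E\|_p^2+C\lambda\int_MW|h|^2\\
 &\le C\lambda^{-2}\|E\|_p^2+C\lambda\,\big\||\nabla W|^2/W\big\|_{a'}\,\|h\|_p^2 .
\end{split}
\end{equation}

\smallskip
\textit{Step 3 (The gradient of $W$):} We have $|\nabla w|\le mw$. By \eqref{eq:hess} and $n\omega\le\lambda$, also
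\[
 -\Delta w=m\dv(w\xi)\le m(q+n\omega)w\le Csw.
\]
Hence $|\nabla W|\le mW$ and $-\Delta W\le C\cK_0F$. Since $a'-1=1/(a-1)$, integration by parts and H\"older's inequality give
\begin{align*}
 \int_M\Big(\frac{|\nabla W|^2}W\Big)^{a'}&\le C\int_MW^{a'-2}|\nabla W|^2=C(a-1)\int_MW^{a'-1}(-\Delta W)\\
 &\le Ca\,\|W\|_{a'}^{a'-1}\|\cK_0F\|_{a'}\le Ca\,\lambda^{-1/(a-1)}\le Cp\,\vartheta^{-1/2}.
\end{align*}
Thus $\||\nabla W|^2/W\|_{a'}\le Cp\,\vartheta^{-1/2}$, and the last term in \eqref{eq:dual} is at most $C\vartheta^{1/2}\|h\|_p^2$ with $C$ independent of $\vartheta$. For small $\vartheta$ it can be absorbed.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:Lp}]
\textit{Step 1 (A priori bound):} We claim that every small solution satisfies
\begin{equation}\label{eq:apriori}
 \|h\|_{C^{1,\alpha}(M)}\le C\eps .
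\end{equation}
For Theorem \ref{thm:main}, Lemma \ref{lem:L2} with $W=1$ gives $\|h\|_{L^2}\le C\eps$, and we apply Proposition \ref{prop:sup} with $p=2$.

For Theorem \ref{thm:Lp} we have $|E|\le C\eps/D$. If $p<n+2$, the hypotheses also hold for the exponent $n+2$ with $C\eps$ in place of $\eps$, by interpolation. So we may assume $p\ge n+2$. Proposition \ref{prop:Lp} gives $\|h\|_{L^p}\le C\eps$, and we apply Proposition \ref{prop:sup} with $K=\frac12$, $A=1$ and $\delta=0$.

\smallskip
\textit{Step 2 (Existence):} Choose $\eps_0$ so that \eqref{eq:apriori} implies $\|h\|_{C^1}\le\eta/2$. Consider the set of $\zeta\in[0,1]$ for which $\Phi(h)=2\zeta E$ has a small solution. It contains $1$, because $\Phi(0)=2E$. It is open by Lemma \ref{lem:open} and the implicit function theorem. It is closed because \eqref{eq:apriori} and the Schauder estimates bound small solutions in $C^{2,\alpha}$; this bound may depend on $(M,\bar g)$. So there is a small solution of $\Phi(h)=0$. By Lemma \ref{lem:operator}, $g_0=(I+h)^{-1}$ is Einstein, and $\|g_0-\bar g\|_{C^{1,\alpha}}\le C\eps$.

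\smallskip
\textit{Step 3 (Curvature):} By \eqref{eq:local}, the curvature tensors of $g_0$ and $\bar g$ differ by at most $C\eps$ in $L^n(B(\tilde x,1/2))$. The lift of $g_0$ is Einstein and uniformly $C^{1,\alpha}$-controlled, so its harmonic radius is bounded below, and its curvature tensor and the covariant derivative of that tensor are bounded \cite{And90}. Suppose that at some point a sectional curvature of $g_0$ lies at distance $u>0$ from the interval $[\min\sec(\bar g),\max\sec(\bar g)]$. Then the two curvature tensors differ by at least $cu-C\eps$ on a ball of radius $cu$. Taking the $L^n$-norm gives $u^2\le C\eps$. This proves the curvature bounds in both theorems.

Finally, let $|\nabla\Ric|\le\Lambda$. Then $\bar g$ is uniformly bounded in $C^{2,\alpha}$ in harmonic charts, and $\|E\|_{C^{0,\alpha}}\le C'\eps^{1-\alpha}$ by interpolation. The Schauder estimates for \eqref{eq:pde} and \eqref{eq:apriori} give $\|h\|_{C^{2,\alpha}}\le C'\eps^{1-\alpha}$.
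\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Let $\sigma=\sigma(n,\frac12)$. We first show that if $|\sec+1|$ is small in terms of $n$, then
\begin{equation}\label{eq:depth}
 D\le C\log(2+\vol(M)).
\end{equation}
Let $d=d(x,\thick)\ge1$. By volume comparison, $\vol\,B(\tilde x,d)\ge ce^{(n-1-\sigma/4)d}$. Proposition \ref{prop:count} with $f=1$ and $\rho=d$ bounds the same volume by $Ce^{(n-1-\sigma/2)d}\vol(M)^{1/2}$. This proves \eqref{eq:depth}.

Now put $p=\max\{2,\log(2+\vol(M))\}$. Then $p+D\le C\log(2+\vol(M))$, and $\vol(M)^{1/p}\le e$ gives $\|E\|_{L^p}\le e\|E\|_{C^0}\le C\eps/p$. So Theorem \ref{thm:Lp} applies with $C\eps$ in place of $\eps$.
\end{proof}

\section{Counterexamples}\label{sec:examples}

The examples for Theorem \ref{thm:sharp} arise by slowly changing a hyperbolic metric inside a Margulis tube. The first family is a higher-dimensional relative of \cite[Proposition 6.1]{HJ22}, and the second uses the twisting construction of Farrell and Jones \cite{FJ93}. We need two rigidity statements.

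\begin{lem}\label{lem:rigid}
There is $\tau_1=\tau_1(n)>0$ such that the following holds. If $(M,g_H)$ is closed and hyperbolic and $g$ is Einstein with $\|g-g_H\|_{C^1}\le\tau_1$, then there is an isometry $(M,g)\to(M,g_H)$ homotopic to the identity.
\end{lem}

\begin{proof}
Let $\phi\colon(M,g)\to(M,g_H)$ be a harmonic map homotopic to the identity \cite{ES64}. The identity $\iota\colon(M,g)\to(M,g_H)$ has tension field $X$ with $|X|\le C\tau_1$. Lift both maps equivariantly to maps into the hyperboloid model, and let $\varrho=d(\phi,\iota)$, so that $\cosh\varrho=-\langle\phi,\iota\rangle$ for the Minkowski product. Then
\begin{align*}
 \Delta_g\cosh\varrho&=(|d\phi|^2+|d\iota|^2)\cosh\varrho-2\langle d\phi,d\iota\rangle-\langle\phi,X\rangle\\
 &\ge(\cosh\varrho-1)\,|d\iota^\perp|^2-|X|\sinh\varrho ,
\end{align*}
where $d\iota^\perp$ is the part of $d\iota$ normal to the geodesic from $\iota$ to $\phi$. Since $|d\iota^\perp|^2\ge1$, evaluating at a maximum of $\varrho$ gives $\varrho\le C\tau_1$.

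Cheng's gradient estimate \cite{Che80} now bounds $d\phi$. In local coordinates the difference $\psi=\phi-\iota$ therefore satisfies $g^{ij}\partial_i\partial_j\psi=O(|\psi|+|d\psi|+\tau_1)$, and interior estimates give $|d\psi|\le C\tau_1$. So $\phi$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. The metric $\phi_*g$ is Einstein and $C\tau_1$-close to $g_H$ in $C^0$, and its tension field relative to $g_H$ vanishes. Thus it solves $\Phi(h)=0$ for the background $g_H$. Lemma \ref{lem:L2} with $W=1$ and $E=0$ gives $h=0$.
\end{proof}

The next lemma adapts the four-dimensional argument of Besson, Courtois and Gallot \cite{BCG95}.

\begin{lem}\label{lem:GB}
For even $n\ge4$ there is $\delta_n>0$ such that the following holds. If a closed manifold $M'$ is homotopy equivalent to a closed orientable hyperbolic $n$-manifold $M$, then every Einstein metric $g$ on $M'$ with $|\sec+1|\le\delta_n$ is hyperbolic.
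\end{lem}

\begin{proof}
The curvature tensor of $g$ is the hyperbolic one plus the Weyl tensor $\mathcal W$. In $(-1)^{n/2}$ times the Chern--Gauss--Bonnet integrand, the term of degree $j$ in $\mathcal W$ is a positive multiple of $(-1)^j$ times the $j$-th Gauss--Bonnet curvature of $\mathcal W$. As $\mathcal W$ is trace-free, the latter is $0$ for $j=1$ and a positive multiple of $|\mathcal W|^2$ for $j=2$. So there are $a_0,a_1>0$ such that, for small $\delta_n$,
\[
 a_0\vol(M)=(-1)^{n/2}\chi(M')\ge\int_{M'}\big(a_0+a_1|\mathcal W|^2\big)\,d\vol_g .
\]
By \cite{BCG95}, $\Ric(g)\ge-(n-1)g$ implies $\vol(M',g)\ge\vol(M)$. Hence $\mathcal W=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\textit{Step 1 (Hyperbolic manifolds):} Belolipetsky and Thomson \cite[Theorem 1.1 and Proposition 4.2]{BT11} construct closed hyperbolic $n$-manifolds $(M,g_H)$ with a closed geodesic of length $\ell\to0$ and with $\vol(M)\le\ell^{-C}$. They cut a finite cover of a fixed arithmetic manifold along two disjoint totally geodesic hypersurfaces and take the double. The short geodesic is the double of a shortest segment between the two hypersurfaces. The fixed manifold may be replaced by any finite cover, so by Sullivan's theorem \cite{Sul79} we can take it to be stably parallelizable. Then $M$ is orientable, and the geodesic meets a closed, two-sided, stably parallelizable hypersurface $\Sigma_0$ exactly once and orthogonally. Its deck transformation is a product of two reflections, so its holonomy is trivial.

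Put $L=\log(1/\ell)$. The Margulis tube of the geodesic is a round tube $\{r<L+O(1)\}$ with metric
\[
 g_H=dr^2+\cosh^2r\,dt^2+\sinh^2r\,g_S,\qquad t\in\bbR/\ell\bbZ,
\]
where $g_S$ is the round metric on $S^{n-2}$. Its volume is at least $c\,\ell^{2-n}$. So $\log\vol(M)$ is comparable to $L$.

\smallskip
\textit{Step 2 (The modified metrics):} Let $R=L/n$ and $\chi(r)=\chi_0(r/R)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$ that equals $1$ near $[0,\frac12]$ and $0$ near $[1,\infty)$. Define $\bar g$ on $M$ by replacing $g_H$ on $\{r\le R\}$ with
\[
 dr^2+e^{-2\tau\chi}\cosh^2r\,dt^2+\sinh^2r\,g_S .
\]
Given an orientation preserving diffeomorphism $\varphi$ of $S^{n-2}$, let $M'$ be obtained by removing $\{r\le R/2\}$ and gluing it back by $\mathrm{id}\times\varphi$. Define $\bar g'$ on $M'$ to be
\[
 dr^2+\cosh^2r\,dt^2+\sinh^2r\,\big((1-\chi)g_S+\chi\,\varphi^*g_S\big)
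\]
on $\{R/2\le r\le R\}$, and hyperbolic elsewhere. In this second case put $\tau=1$.

Both metrics are hyperbolic outside the shell $\{R/2\le r\le R\}$. On a unit ball centred in the shell, freezing $\chi$ at its central value changes the metric by $O(\tau/R)$ in $C^3$. The frozen metric is hyperbolic in the first case. In the second, its curvature tensor differs from the hyperbolic one by $O(e^{-R})$ in $C^1$. So $|\sec+1|+|\nabla\Ric|\le C\tau/R$. The shell has volume at most $C\ell e^{(n-1)R}=C\ell^{1/n}\to0$. This proves (a).

The first part of (b) is \eqref{eq:depth}. The $t$-circles are not contractible and have length at most $\ell\cosh r$, so $\{r\le L-C\}$ is still thin. Hence $D\ge cL$ on the shell, which gives the second part of (b).

\smallskip
\textit{Step 3 (Property (c)):} Let $g$ be Einstein with $\|g-\bar g\|_{C^1}\le\tau$. Then $\|g-g_H\|_{C^1}\le C\tau\le\tau_1$ if $\tau_0$ is small. By Lemma \ref{lem:rigid}, every loop freely homotopic to the core has $g$-length at least $\ell$. But the $g$-length of the core is at most $\sqrt{1+\tau}\,e^{-\tau}\ell<\ell$, a contradiction.

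\smallskip
\textit{Step 4 (The last assertion):} Let $n\ge8$ be divisible by $4$. There is an exotic $(n-1)$-sphere $\Sigma=D^{n-1}\cup_\varphi D^{n-1}$ \cite{KM63}, and we form $M'$ with this $\varphi$. The diffeomorphism type of $M'$ does not depend on the radius of the reglued tube, so we may take a tube that meets $\Sigma_0$ in a single disc. Coning off $\varphi$ gives a homeomorphism $M'\to M$, and we regard $M'$ as a smooth structure on $M$. On a collar of $\Sigma_0$ this structure is $(\Sigma_0\#\Sigma)\times\bbR$.

Suppose that $M'$ has an Einstein metric with $|\sec+1|\le\delta_n$. By Lemma \ref{lem:GB} it is hyperbolic, so by Mostow rigidity the homeomorphism $M'\to M$ is homotopic to a diffeomorphism. Homotopic homeomorphisms of a closed hyperbolic manifold of dimension at least five are topologically pseudo-isotopic \cite{FJ89a}. Therefore the smooth structure $M'$ is concordant to the standard one. Restrict the concordance to the collar. By the product structure theorem \cite{KS77}, crossing with $\bbR$ is a bijection on concordance classes of smooth structures in dimensions at least five. So $\Sigma_0\#\Sigma$ is concordant to $\Sigma_0$. But for a closed stably parallelizable manifold of dimension at least five, connected sum with an exotic sphere always changes the concordance class \cite[Section 2]{FJ89b}. This contradiction completes the proof.
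\end{proof}

\end{document}
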